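\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=27mm]{geometry}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Cor}{Corollary}[section]
\newtheorem{Lem}{Lemma}[section]
\numberwithin{equation}{section}

\def\R{{\bf R}}
\def\Z{{\bf Z}}
\def\E{{\bf E}}
\def\Prob{{\bf P}}
\def\F{{\cal F}}
\def\e{\varepsilon}
\def\x{{\bf x}}
\def\z{{\bf z}}
\def\0{{\bf 0}}
\def\1{{\bf 1}}
\def\pf{\noindent{\it Proof.}\ }

\begin{document}

\begin{center}
{\bf Brownian hitting of a distant line among Poissonian discs:\\
the KPZ equation and the gap between the quenched and annealed\\ Lyapunov exponents}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip\noindent
{\it running head}: Hitting of a distant line among Poissonian discs

\smallskip\noindent
{\it key words}: Wiener sausage, Poissonian obstacles, harmonic measure, Lyapunov exponent, KPZ equation.

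\begin{abstract}
Planar Brownian motion is killed on the unit discs centred at the points of a Poisson process of intensity $\nu$. Its probability of reaching a distant line decays exponentially in the distance. The rate is $\alpha$ for a typical configuration, and $\beta$ for the average, which is an exponential moment of the area of the Wiener sausage. We prove that
$\alpha/\beta=1+(1+o(1))\pi^2/(24\log^2\nu)$ as $\nu\to0$.
We also prove that, at distances of order $\nu^{-1/2}|\log\nu|^{5/2}$, the rescaled hitting density on the line converges to the fundamental solution of the stochastic heat equation. Tracy--Widom fluctuations follow in an iterated limit. The motion has no drift and no killing other than by the discs.
\end{abstract}

\section{Introduction and summary of main results}

Let $A$ be the union of the closed unit discs centred at the points of a Poisson process $\omega$ of intensity $\nu$ in $\R^2$. This paper concerns the hitting distribution
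\begin{equation}\label{H}
H(\x,L;y)\,dy=P_\x[\,T_L<\sigma_A,\ \eta_{T_L}\in dy\,]
\end{equation}
and its total mass $u(\x,L)$. Here $B_t=(\xi_t,\eta_t)$ is a standard Brownian motion started at $\x$ under $P_\x$, $\sigma_A$ is its entrance time into $A$, and $T_L=\inf\{t:\xi_t=L\}$. Thus $H$ is the harmonic measure of a line in a randomly perforated plane. We write $\Prob$ and $\E$ for the law of $\omega$ and its expectation, $S[s,t]$ for the Wiener sausage swept by the disc during $[s,t]$, and $|\cdot|$ for area. Then
\begin{equation}\label{a}
a(L):=\E\,u(\0,L)=E_\0\exp\{-\nu|S[0,T_L]|\}.
\end{equation}

Since area is subadditive, $a(L+L')\ge a(L)a(L')$, so the annealed exponent
$$\beta=-\lim_{L\to\infty}L^{-1}\log a(L)$$
exists. For small $\nu$ the set $\R^2\setminus A$ has exactly one unbounded component $\Omega$ (see \cite{MR}). For $\x\in\Omega$ let $\alpha_-$ and $\alpha_+$ be the lower and upper limits of $-L^{-1}\log u(\x,L)$ as $L\to\infty$. They do not depend on $\x$, by Harnack's inequality, and are therefore a.s.\ constant by ergodicity. We write $\alpha$ for either of them, so that no existence theorem is needed. Quenched and annealed Lyapunov exponents of this kind were introduced by Sznitman \cite{Sz94}, \cite{Sz95}, \cite{Sz98}. In his theory they are the critical drifts for ballistic behaviour of the surviving motion.

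The basic question about the two exponents is whether they differ, and by how much. It asks whether the sausage functional (\ref{a}) describes a typical configuration. Leading-order asymptotics for sparse or weak potentials are studied in \cite{EL}, \cite{KMZ} and \cite{MM}; that order does not separate the exponents. For lattice walks in a random potential, Flury \cite{Fl} and Zygouras \cite{Z09} prove equality at weak disorder in dimensions four and higher, and Zygouras \cite{Z13} proves strict inequality in dimensions two and three. The annealed lattice model at the critical drift is analysed by Ioffe and Velenik \cite{IV}. In the plane the model is expected to belong to the Kardar--Parisi--Zhang (KPZ) class, and W\"uthrich \cite{Wu} proves superdiffusivity for a truncated soft potential.

More is known for {\it directed} polymers. Alberts, Khanin and Quastel \cite{AKQ1} prove convergence to the stochastic heat equation; see \cite{Co} for a Poisson environment. Following the bounds of Lacoin \cite{La}, Nakashima \cite{Na} finds the exact high temperature asymptotics of the free energy. For an undirected model, the closest result known to us is that of Quastel, Ram\'\i rez and Vir\'ag \cite{QRV}, who obtain the KPZ equation from the planar heat equation with a Wick ordered white noise potential. Wick ordering removes the interaction of a path with itself. In (\ref{a}) this interaction is present and attractive, and nothing but the discs makes the path advance at a positive speed.

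Our starting point is Uchiyama's formula \cite{U} for the sausage of a Brownian bridge to a distant point. If the speed $v$ of the bridge is small and $v^2t>1$, the expected area at time $t$ is asymptotic to $\pi t/\log(1/v)$. This suggests that crossing at speed $v$ costs $\frac12v+\pi\nu/(v\log(1/v))$ per unit length, which is least for $v$ near the small root $\rho$ of
\begin{equation}\label{rho}
\rho^2\log(1/\rho)=2\pi\nu .
\end{equation}
Half of Uchiyama's coefficient at this speed turns out to measure the strength of the disorder. We denote it by $\e$. As $\nu\to0$,
\begin{equation}\label{eps}
\e:=\frac{\pi}{2\log(1/\rho)}\sim\frac{\pi}{\log(1/\nu)},\qquad \rho\sim\sqrt{\frac{4\pi\nu}{\log(1/\nu)}} .
\end{equation}
Let $Z(\tau;x,y)$ be the solution of $\partial_\tau Z=\frac12\partial_y^2Z+Z\dot W$ with initial value $\delta_x$, where $\dot W$ is space-time white noise. Its logarithm is the solution of the KPZ equation.

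\medskip\noindent
{\sc Summary of Main Results.}

\medskip
I. Case $L\to\infty$ with $\nu$ fixed.

\smallskip
(i) [Theorem \ref{gap}] {\it The exponents satisfy $\alpha>\beta$ for all small $\nu$. As $\nu\to0$, $\beta\sim\rho$ and}
\begin{equation}\label{main}
\frac{\alpha}{\beta}=1+\frac{\pi^2}{24\log^2\nu}\,(1+o(1)).
\end{equation}

II. Case $\nu\to0$ with $\rho\e^2L\to\tau\in(0,\infty)$.

\smallskip
(ii) [Theorem \ref{kpz}] {\it As a random function of $y$,
$$\frac{e^{\beta L}}{\rho\e}\,H\Big(\0,L;\frac{y}{\rho\e}\Big)\ \Longrightarrow\ Z(\tau;0,y)$$
in law in the space $L^1(\R)$.}

\smallskip
(iii) [Corollary \ref{tw}] {\it If first $\nu\to0$ and then $\tau\to\infty$, the law of $2\tau^{-1/3}(\log u(\0,L)+\alpha L)$ converges to the GOE Tracy--Widom distribution.}

\medskip
{\sc Remark 1.} Statement (i) does not follow from (ii), because the limits are taken in the opposite order. To exchange them we follow the scheme used for directed polymers in \cite{La} and \cite{Na}: fractional moments on large blocks give one bound, and a renormalization argument gives the other. The additional work lies in controlling paths that turn back or linger in clearings, and in the vanishing of $u$ on $A$. We do not obtain Tracy--Widom fluctuations for fixed $\nu$.

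\medskip
{\it From now on all lengths are multiplied by $\rho$.} The discs, including the one that sweeps the sausage, then have radius $\rho$, and the intensity is
$$n=\nu/\rho^2=1/(4\e).$$
We keep the letters $u,H,a,\alpha,\beta$ in the new units. We fix auxiliary scales
\begin{equation}\label{scales}
\ell\in[\e^{-1/100},2\e^{-1/100}],\qquad b=\e^{-1/1000},\qquad \delta=\e^{1/6},\qquad w=e^{-b/2}.
\end{equation}
Throughout, $\e$ is small, and $o(1)$ refers to $\e\to0$ and is uniform in $\ell$. The positive constants $c,C$ do not depend on $\e$ or $\ell$. We write $P=P_\0$, and $\tilde P$ for the law of Brownian motion with drift ${\bf e}=(1,0)$. Coordinates in the plane are denoted by $x_1,x_2$.

\medskip
The remaining sections are as follows.

\smallskip
\S2. The stochastic heat equation.

\S3. The mean hitting probability of a distant line.

\quad 3.1. Good pieces. \quad 3.2. Bad pieces and the exponent $\beta$.

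\S4. The hitting distribution in case $\e^2L\to\tau$.

\quad 4.1. The second moment. \quad 4.2. Identification of the limit.

\S5. The hitting probability in case $L\to\infty$.

\quad 5.1. An upper bound of $\alpha_+$. \quad 5.2. A lower bound of $\alpha_-$.

\S6. Miscellaneous estimates concerning the sausage.

\smallskip\noindent
The three lemmas of \S6 are used in \S\S3--5 and are proved independently of those sections.

\section{The stochastic heat equation}

Put $p_t(x)=(2\pi t)^{-1/2}e^{-x^2/2t}$. The fundamental solution of the stochastic heat equation is
\begin{equation}\label{chaos}
Z(s,x;t,y)=\sum_{k\ge0}\int_{s<t_1<\dots<t_k<t}\int_{\R^k}\prod_{i=1}^{k+1}p_{t_i-t_{i-1}}(y_i-y_{i-1})\prod_{i=1}^kW(dt_i\,dy_i),
\end{equation}
where $(t_0,y_0)=(s,x)$ and $(t_{k+1},y_{k+1})=(t,y)$. We write $Z(\tau;x,y)=Z(0,x;\tau,y)$. This kernel is positive and satisfies the Chapman--Kolmogorov equation \cite{AKQ2}. From (\ref{chaos}) one sees that $Z(s,x;t,y)$ has the law of $e^{-(y-x)^2/2(t-s)}Z(t-s;0,0)$, and that its second moment is at most $Cp_{t-s}(y-x)^2$ for $t-s\le2$. Moreover $\E\int Z(\tau;x,y)^2dy=M_1(\tau)$, where
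\begin{equation}\label{Mp}
M_p(\tau)=\sum_{k\ge0}p^k\int_{0=t_0<t_1<\dots<t_k<t_{k+1}=\tau}\ \prod_{i=1}^{k+1}\frac1{\sqrt{4\pi(t_i-t_{i-1})}}\,dt_1\cdots dt_k<\infty .
\end{equation}

We use three results on large $\tau$. Part (a) is a consequence of the theorem of Amir, Corwin and Quastel \cite{ACQ}, and (b) is due to Das and Tsai \cite{DT}. Part (c) is the flat case of the convergence theorems of \cite{QS} and \cite{Vi}; it is needed only for Corollary \ref{tw}.

\begin{Thm}\label{known} As $\tau\to\infty$,

{\rm (a)} $\tau^{-1}\log Z(\tau;0,0)\to-1/24$ in probability;

{\rm (b)} $\tau^{-1}\log\E\,Z(\tau;0,0)^\theta\to(\theta^3-\theta)/24$ for each $\theta>0$;

{\rm (c)} $2\tau^{-1/3}\big(\log\int Z(\tau;0,y)dy+\tau/24\big)$ converges in law to the GOE Tracy--Widom distribution.
\end{Thm}

\begin{Lem}\label{HS} There is a universal $C$ such that, for $\tau>2$, $0<\theta<1$ and $j\in\Z$,
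$$\E\,\|Z(\tau;\cdot,\cdot)\|^\theta_{L^2([-1,2]\times[j,j+1])}\le Ce^{-\theta j^2/2(\tau+2)}\,\E\,Z(\tau+2;0,0)^\theta .$$
\end{Lem}

\pf Let ${\cal G}$ be generated by the noise in the time interval $[1,\tau-1]$, and put
$$V=\iint p_2(x')Z(1,x';\tau-1,y')p_2(j-y')\,dx'dy'.$$
For $x\in[-1,2]$ and $y\in[j,j+1]$ we have $p_1(x'-x)\le Cp_2(x')$ and $p_1(y-y')\le Cp_2(j-y')$. The Chapman--Kolmogorov equation and Minkowski's inequality then give $\E[Z(\tau;x,y)^2|{\cal G}]\le CV^2$. By Jensen's inequality the left side of the assertion is at most $C\,\E V^\theta$.

In the same way $X=Z(-1,0;\tau+1,j)$ satisfies $\E[X|{\cal G}]=V$ and $\E[X^2|{\cal G}]\le CV^2$. The Paley--Zygmund inequality yields $\Prob[X\ge V/2\,|\,{\cal G}]\ge c$, whence $\E V^\theta\le C\,\E X^\theta$. \qed

\section{The mean hitting probability of a distant line}

\subsection{Good pieces}

The $j$-th {\it piece} is the path on $[T_{(j-1)\ell},T_{j\ell}]$, shifted so as to start at the origin at time zero. Under $P$ the pieces are independent and identically distributed. Put
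$$S_j=S[T_{(j-1)\ell},T_{j\ell}],\qquad Y_j=\eta_{T_{j\ell}} .$$
We call the first piece {\it good} if for all $0\le s\le t\le T_\ell$
\begin{align}
|B_t-B_s-(t-s){\bf e}|&\le b\,(1+\sqrt{t-s}\,),\label{G1}\\
\big|\,n|S[s,t]|-\tfrac12(t-s)\big|&\le\delta .\label{G2}
\end{align}
The same definition applies to the other pieces.

By (\ref{G1}), a good piece has $T_\ell=\ell+O(b\sqrt\ell)\le2\ell$ and $\xi_t\ge-b^2/2$, and $\xi_s\ge\ell-b^2-1$ implies $T_\ell-s\le4b^2$. Together with (\ref{G2}) this gives
\begin{equation}\label{shape}
\begin{gathered}
S_1\subset[-b^2,\ell+1]\times[-\ell,\ell],\qquad n|S_1|=\tfrac12\ell(1+o(1))\le\ell,\\
n\,|S_1\cap\{x_1\ge\ell-b^2\}|\le3b^2 .
\end{gathered}
\end{equation}
In particular, the sausages of good pieces meet only if the pieces are consecutive.

Let $Q$ be the law under which the pieces are independent, each with distribution
$$\zeta^{-1}\1_{\{\rm good\}}\,e^{-n|S_1|}\,dP ,$$
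where $\zeta$ is the normalizing constant. Define
$$O_j=n|S_j\cap S_{j+1}|,\qquad \gamma=-\frac{\log\zeta+E_QO_1}{\ell},\qquad D_N=\exp\Big\{\sum_{j<N}O_j-NE_QO_1\Big\}.$$
By inclusion and exclusion we have, as measures on the first $N$ pieces,
\begin{equation}\label{tilt}
\1_{\{\rm all\ good\}}\,e^{-n|S[0,T_{N\ell}]|}\,dP=e^{-\gamma N\ell}D_N\,dQ .
\end{equation}
Primes will denote a second, independent path with law $Q$. Let $f_d$ be the supremum of the density of $Y_d-Y_d'$.

\begin{Lem}\label{Q}
{\rm (a)} $\zeta=e^{-\ell}(1+o(1))$, and $dQ\le(1+o(1))\,d\tilde P$ on one piece.

{\rm (b)} Under $Q$ the process $\e Y_{\lfloor t/\e^2\ell\rfloor}$ converges in law to Brownian motion, and $Q[|Y_d|\ge y]\le2e^{-cy^2/d\ell}$. The density of $Y_d$ is at most $C/\sqrt{d\ell}$. Moreover $c\le\sqrt{d\ell}\,f_d\le C$, and $\sqrt{4\pi d\ell}\,f_d\to1$ as $d\to\infty$ and $\e\to0$.

{\rm (c)} For each fixed real $p$, $|\log E_QD_N^p|\le o(1)(1+\e^2N\ell)$ uniformly in $N$. Also $\gamma=1+o(1)$.
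\end{Lem}

\pf (a) On one piece $d\tilde P=e^{\ell-T_\ell/2}dP$. Apply Gaussian bounds to the increments between integer times and to the oscillations on unit intervals. They show that, with $\tilde P$-probability at least $1-e^{-cb^2}$, (\ref{G1}) holds on all of $[0,2\ell]$, and then $T_\ell\le2\ell$. Thus
\begin{equation}\label{G1fail}
\tilde P[\text{(\ref{G1}) fails}]\le e^{-cb^2}.
\end{equation}
By Lemma \ref{conc}, $\tilde P[T_\ell\le2\ell,\ \text{(\ref{G2}) fails}]\le e^{\ell-\ell^4}$. So $\tilde P[{\rm good}]\to1$. On good pieces $e^{-n|S_1|}dP=e^{-\ell+O(\delta)}d\tilde P$, and (a) follows.

(b) Under $\tilde P$ the variable $Y_1/\sqrt\ell$ is centred normal with the independent random variance $T_\ell/\ell$. This variance tends to one in probability, and its reciprocal has mean $1+1/\ell$. Hence the density of $Y_1/\sqrt\ell$ is uniformly bounded and tends to $p_1$ in $L^1$. By (a) the same is true under $Q$.

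Under $Q$ the law is also symmetric, and it is uniformly subgaussian because $T_\ell\le2\ell$. This gives the invariance principle and the tail bound. The characteristic function of $Y_1/\sqrt\ell$ is bounded in $L^2$ and has modulus at most $e^{-c(t^2\wedge1)}$. The statements on densities now follow by Fourier inversion and dominated convergence; the lower bound of $f_d$ follows from Chebyshev's inequality.

(c) Condition on the $j$-th piece and apply (a) and Lemma \ref{kac} to the set $S_j\cap\{x_1\ge j\ell-b^2\}$. By (\ref{shape}) we get $E_QO_j^k\le2\,k!\,m^k$ with $m=Cb^2\e\log(1/\e)$. Therefore
$$E_Qe^{2p(O_j-E_QO_j)}\le e^{C_pm^2}.$$
The $O_j$ with even $j$ are independent, and so are those with odd $j$. The Schwarz and Jensen inequalities give $|\log E_QD_N^p|\le C_p(m+Nm^2)$. Since $m\to0$ and $m^2=o(\e^2\ell)$, both assertions follow. \qed

\subsection{Bad pieces and the exponent $\beta$}

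Put $g_0=1$ and
\begin{align*}
g_N&=E\big[e^{-n|S[0,T_{N\ell}]|};\ \text{the first $N$ pieces are good}\big]=e^{-\gamma N\ell}E_QD_N,\\
g_N'&=E\big[e^{-n|S[0,T_{N\ell}]\cap\{x_1>-\ell^3\}|};\ \text{they are not all good}\big].
\end{align*}
Then $g_N\le a(N\ell)\le g_N+g_N'$, and $g_{i+j}\ge g_ig_j$. The truncation at $x_1=-\ell^3$ is for use in \S5.2.

\begin{Prop}\label{bad} $g_N'\le e^{-b}g_N$ for $1\le N\le\e^{-3}$. Moreover $\beta=\gamma+o(\e^2)$.
\end{Prop}

\pf {\bf Step 1.} Put $a^+(L)=E\exp\{-n|S[0,T_L]\cap\{x_1>1\}|\}$. We claim that
\begin{equation}\label{aplus}
a^+(L)\le CL\,a(L)\qquad(L\ge4).
\end{equation}
Consider $T_3$ and the successive times at which $\xi$ returns to $3$ after visiting $2$. The expected number of these times before $T_L$ is $L-2$. After the last of them the sausage lies in $\{x_1>1\}$. Keeping only this part of it and using the strong Markov property, we get $a^+(L)\le(L-2)a(L-3)$. Now $a(L)\ge a(3)a(L-3)$. Finally $a(3)\ge c$, by Lemma \ref{conc} and $P[T_3\le1]>0$.

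\smallskip
{\bf Step 2.} Let $F$ be a Borel set whose part within distance $2\ell^2$ of the origin has area at most $10\ell^2\e$. We claim that
\begin{equation}\label{onebad}
E\big[e^{-n|S_1\setminus F|};\ \text{the first piece is not good}\big]\le e^{-\ell-cb^2}.
\end{equation}
By Lemmas \ref{kac} and \ref{conc}, the following hold outside an event of probability $e^{-3\ell}$:
\begin{itemize}
\item the path stays within distance $\ell^2$ of the origin up to time $4\ell$;
\item $n|S[0,4\ell]\cap F|\le1$;
\item (\ref{G2}) is valid for all $s\le t\le4\ell$.
\end{itemize}
When they hold, the integrand in (\ref{onebad}) is at most $\exp\{2-\frac12(T_\ell\wedge4\ell)\}$. So the case $T_\ell>4\ell$ contributes at most $e^{2-2\ell}$. If $T_\ell\le4\ell$, it is (\ref{G1}) that must fail, and by (\ref{G1fail}) this case contributes at most $e^{2-\ell-cb^2}$. This proves (\ref{onebad}).

\smallskip
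{\bf Step 3.} Let $j$ be the first index of a piece that is not good, and put $F=S_1\cup\dots\cup S_{j-1}\cup\{x_1\le-\ell^3\}$. By (\ref{shape}), $F$ satisfies the hypothesis of Step 2 relative to the starting point of that piece. The set $S[0,T_{N\ell}]\cap\{x_1>-\ell^3\}$ contains the three disjoint sets
$$S_1\cup\dots\cup S_{j-1},\qquad S_j\setminus F,\qquad S[T_{j\ell},T_{N\ell}]\cap\{x_1>j\ell+1\}.$$
Consequently
$$g_N'\le\sum_{j=1}^Ng_{j-1}\,e^{-\ell-cb^2}\,a^+((N-j)\ell).$$
Suppose the asserted bound holds for all indices below $N$. Then $a^+((N-j)\ell)\le CN\ell\,g_{N-j}$ by (\ref{aplus}). Since $e^{-\ell}\le2g_1$ and $g_{j-1}g_1g_{N-j}\le g_N$, we obtain
$$g_N'\le CN^2\ell e^{-cb^2}g_N\le e^{-b}g_N .$$
The first assertion follows by induction.

\smallskip
{\bf Step 4.} Supermultiplicativity gives $a(L)\le e^{-\beta L}$. The sets $S[T_{iL},T_{(i+1)L}]\cap\{x_1>iL+1\}$, $i\ge0$, are disjoint, so $a(kL)\le a^+(L)^k$. With (\ref{aplus}) this shows that
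$$a(L)\le e^{-\beta L}\le CL\,a(L).$$
Take $L=N\ell$ with $N=\lfloor\e^{-3}\rfloor$. Then $g_N\le a(L)\le2g_N$ and $L^{-1}\log L=o(\e^2)$. Lemma \ref{Q}(c) now gives $\beta=\gamma+o(\e^2)$. \qed

\section{The hitting distribution in case $\e^2L\to\tau$}

In this section $\tau>0$ is fixed and the constants may depend on it.

\begin{Thm}\label{kpz} If $\e^2L\to\tau$, then $\e^{-1}e^{\beta L}H(\0,L;\cdot/\e)$ converges in law to $Z(\tau;0,\cdot)$ in $L^1(\R)$.
\end{Thm}

Let $N$ be such that $\e^2N\ell\to\tau$, and write $S=S[0,T_{N\ell}]$ and $D=D_N$. The good paths define the random kernel
$$G(y,dy')=P_{(0,y)}[\,T_{N\ell}<\sigma_A,\ \text{the first $N$ pieces are good},\ Y_N\in dy'\,].$$
Let $\psi(y)=w/\pi(w^2+y^2)$ be the hitting density of a line at distance $w$ in the absence of discs, and let $\varphi=\psi\1_{[-1,1]}$. We identify these functions with their convolution kernels, and denote composition of kernels by juxtaposition. By (\ref{tilt}), with $Y_0=x/\e$,
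\begin{equation}\label{Ze}
Z_\e(x,y):=\frac{e^{\gamma N\ell}}{\e}(G\varphi)\Big(\frac x\e,\frac y\e\Big)
=E_Q\Big[D\,e^{n|S|}\1_{\{\omega(S)=0\}}\,\frac1\e\varphi\Big(\frac y\e-Y_N\Big)\Big].
\end{equation}

\begin{Prop}\label{conv} For each finite measure $\lambda$ of compact support on $\R$, $Z_\e$ converges in law to $Z(\tau;\cdot,\cdot)$ in $L^2(\lambda(dx)dy)$. Moreover
\begin{equation}\label{tail}
\E\int_{|y-x|\ge R}Z_\e(x,y)^2dy\le Ce^{-cR^2}\qquad(R\ge0).
\end{equation}
\end{Prop}

\subsection{The second moment}

Take two independent paths with law $Q$ and the same starting point. Put
$$I=n|S\cap S'|,\qquad \Delta_j=Y_j-Y_j',\qquad d\mu=\e^{-1}(\varphi*\varphi)(\Delta_N)\,d(Q\otimes Q).$$
From (\ref{Ze}) we get
\begin{equation}\label{second}
\E\int Z_\e(x,y)^2dy=\int DD'e^I\,d\mu .
\end{equation}

\begin{Lem}\label{replica} For each $p\ge1$, $\limsup_{\e\to0}\int e^{pI}d\mu\le M_p(\tau)$.
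\end{Lem}

\pf With $S_0=S_0'=\emptyset$ we have $I\le\sum_{j\le N}I_j$, where
$$I_j=n\big(|S_j\cap S_j'|+|S_j\cap S_{j-1}'|+|S_{j-1}\cap S_j'|\big)\le3\ell .$$
Let $\F_j$ be generated by the first $j$ pieces of both paths. We apply Lemma \ref{kac} to each term of $I_j$, conditioning on one of its two sausages. With $m'=C\ell\e\log(1/\e)$ this gives $E[I_j^k|\F_{j-1}]\le2\,k!\,(m')^k$. Hence
\begin{equation}\label{crude}
E[e^{pI_j}-1|\F_{j-1}]\le C_pm',\qquad E[e^{pI_j};I_j>\sqrt\e\,|\F_{j-1}]\le\exp(-\e^{-1/4}).
\end{equation}

Next let $l_j(s)$ be the $Q$-mean length of the section $S_j\cap\{x_1=s\}$. It vanishes outside $[(j-1)\ell-b^2,j\ell+1]$. By Lemmas \ref{Q}(a) and \ref{kac}(c) it is at most $2\e(1+o(1))$. For $j\ge3$, $I_j$ is a function of $\Delta_{j-2}$ and of the pieces numbered $j-1$ and $j$, and these pieces are independent of $\F_{j-2}$. By Fubini's theorem,
\begin{equation}\label{coupling}
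\int E[I_j\,|\,\Delta_{j-2}=y]\,dy=n\int(l_j^2+2l_jl_{j-1})\,ds\le(1+o(1))\,\e\ell .
\end{equation}
Combining (\ref{crude}) and (\ref{coupling}), we find for $i<j$ that $E[e^{pI_j}-1|\F_i]\le\kappa(j-i)$, where
$$\kappa(1)=\kappa(2)=C_pm',\qquad \kappa(d)=(1+o(1))\,p\,\e\ell f_{d-2}\quad(3\le d\le N).$$
For the last piece we use $\varphi*\varphi\le1/w$ and the second bound in (\ref{crude}). For $i<N$ they give
$$E\big[e^{pI_N}\e^{-1}(\varphi*\varphi)(\Delta_N)\,\big|\,\F_i\big]\le(1+o(1))\,\e^{-1}f_{N-i}.$$
Now expand $\prod_{j<N}(1+(e^{pI_j}-1))$ and condition successively, beginning with the last factor. The result is
\begin{equation}\label{series}
\int e^{pI}d\mu\le(1+o(1))\sum_{k\ge0}\ \sum_{0=j_0<j_1<\dots<j_k<N}\e^{-1}f_{N-j_k}\prod_{i=1}^k\kappa(j_i-j_{i-1}).
\end{equation}

Put $h=\e^2\ell$. By Lemma \ref{Q}(b), $\e^{-1}f_d\le C(dh)^{-1/2}$, and $\e^{-1}f_d\sim(4\pi dh)^{-1/2}$ for large $d$. Let $\bar\kappa(d)=\kappa(d)+h\e^{-1}f_d$. Then
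\begin{equation}\label{short}
\sum_{d\le sN}\bar\kappa(d)\le C\sqrt s+o(1)\qquad(0<s\le1).
\end{equation}
So $\sum_{d\le N}\bar\kappa(d)e^{-rdh}\le\frac12$ for a fixed large $r$.

In the $k$-th term of (\ref{series}), one of the $k+1$ gaps is at least $N/(k+1)$. For that gap $\bar\kappa(d)/h\le C(k+1)$. Summing over the other gaps, we see that the term is at most $Ce^{rNh}(k+1)^22^{-k}$. The same argument with (\ref{short}) shows that, for fixed $k$, the configurations with a gap below $sN$ contribute $O(\sqrt s)+o(1)$. The remaining ones form a Riemann sum for the $k$-th term of (\ref{Mp}). The lemma follows by dominated convergence. \qed

\medskip
Let $\Phi\ge0$ depend on only one of the two paths. Integrating out the other path and using Lemma \ref{Q}(b), we get $\int\Phi\,d\mu\le CE_Q\Phi$. By Lemma \ref{Q}(c), therefore, $\int|D-1|^pd\mu\to0$ for every $p\ge1$, and likewise for $D'$. H\"older's inequality, (\ref{second}) and Lemma \ref{replica} now give
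\begin{equation}\label{sharp}
\limsup_{\e\to0}\E\int Z_\e(x,y)^2dy\le M_1(\tau)=\E\int Z(\tau;x,y)^2dy .
\end{equation}
The expectations here do not depend on $x$.

The left side of (\ref{tail}) is at most $\int DD'e^I\1\{|Y_N-Y_0|\ge R/\e-1\}\,d\mu$. So (\ref{tail}) follows in the same way from the tail bound in Lemma \ref{Q}(b).

\subsection{Identification of the limit}

\noindent{\it Proof of Proposition \ref{conv}.}
For an integer $r\ge1$, divide $(0,\tau]\times(-r,r]$ into cells $R$ with sides $\tau2^{-r}$ and $2^{-r}$. Let $R_\e$ be the image of $R$ under $(t,y)\mapsto(t/\e^2,y/\e)$, so that $n|R_\e|=|R|/4\e^4$. Put
$$W_R=-2\e^2\big(\omega(R_\e)-n|R_\e|\big),\qquad v_R=2\e^2n|S\cap R_\e|/|R| .$$
The variables $W_R$ converge jointly in law to the white noise masses $W(R)$. The $v_R$ are uniformly bounded, by (\ref{shape}).

Let $Z_\e^r$ be the conditional expectation of $Z_\e$ given all the $W_R$. Since $|S\cap R_\e|/|R_\e|=2\e^2v_R$, it is obtained from (\ref{Ze}) on replacing $e^{n|S|}\1_{\{\omega(S)=0\}}$ by
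$$\prod_R(1-2\e^2v_R)^{\omega(R_\e)}e^{2\e^2v_Rn|R_\e|}=\exp\Big\{\sum_R\big(v_RW_R-\tfrac12v_R^2|R|\big)+o(1)\Big\}.$$
The error is uniform as long as the $W_R$ stay bounded.

By (\ref{shape}), each $S_j$ has diameter $O(\ell)=o(1/\e)$, $n|S_j|\sim\ell/2$ and $O_j=o(\ell)$. The invariance principle of Lemma \ref{Q}(b) therefore shows that $(\e Y_N,(v_R))$ converges in law to $(X_\tau,(\bar v_R))$. Here $X$ is a linear Brownian motion started at $x$, and $\bar v_R=|R|^{-1}\int_0^\tau\1_R(t,X_t)dt$. Also $D\to1$ in $L^1(Q)$. Hence, jointly for finitely many continuous $f$ of compact support,
\begin{equation}\label{fd}
\langle Z_\e^r,f\rangle\ \Longrightarrow\ \int\lambda(dx)\,E_x\Big[f(x,X_\tau)\exp\sum_R\big(\bar v_RW(R)-\tfrac12\bar v_R^2|R|\big)\Big].
\end{equation}
The right side is $\langle Z^r,f\rangle$, where $Z^r$ is the conditional expectation of $Z=Z(\tau;\cdot,\cdot)$ given the $W(R)$. Indeed, this conditioning projects each kernel in (\ref{chaos}), in every variable, on the span of the indicators of the cells. The result is the chaos expansion of the right side of (\ref{fd}).

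Choose an orthonormal basis of $L^2(\lambda(dx)dy)$ consisting of such functions $f$, and let $\Pi_r$ be the projection on the first $r$ of them. By (\ref{fd}), $\Pi_rZ_\e^r\Rightarrow\Pi_rZ^r$. The map $Z_\e\mapsto\Pi_rZ_\e^r$ is an orthogonal projection. So (\ref{sharp}) and Fatou's lemma give
$$\limsup_{\e\to0}\E\|Z_\e-\Pi_rZ_\e^r\|^2\le\E\|Z\|^2-\E\|\Pi_rZ^r\|^2=\E\|Z-\Pi_rZ^r\|^2 .$$
The right side tends to zero as $r\to\infty$, by martingale convergence. Hence $Z_\e\Rightarrow Z$. \qed

\medskip\noindent{\it Proof of Theorem \ref{kpz}.}
Choose $N$ and $\ell$ so that $L=N\ell+w$. Ignoring the discs after time $T_{N\ell}$, we get $H(\0,L;\cdot)\le H(\0,N\ell;\cdot)*\psi$. The mean masses of the two sides are $a(L)$ and $a(N\ell)$. We have $a(L)\ge a(N\ell)a(w)$, and $a(w)\to1$ by Lemma \ref{conc}, since $P[T_w\le w]\to1$. By Proposition \ref{bad},
$$\E\|H(\0,L;\cdot)-G\varphi(0,\cdot)\|_1\le(1-a(w))a(N\ell)+g_N'+g_N\|\psi-\varphi\|_1=o(e^{-\gamma N\ell}),$$
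and $\beta L-\gamma N\ell\to0$. It remains to apply Proposition \ref{conv} with $\lambda=\delta_0$. In view of (\ref{tail}), the convergence there holds in $L^1(\R)$ as well. \qed

\section{The hitting probability in case $L\to\infty$}

\begin{Thm}\label{gap} As $\e\to0$, $\beta\to1$ and $\alpha_\pm=\beta+\frac1{24}\e^2(1+o(1))$.
\end{Thm}

By (\ref{eps}), this is statement (i) in the original units. Combining it with Theorems \ref{kpz} and \ref{known}(c), we obtain (iii).

\begin{Cor}\label{tw} If $\e^2L\to\tau$, then $e^{\alpha L}u(\0,L)\Rightarrow e^{\tau/24}\int Z(\tau;0,y)dy$. Hence $2\tau^{-1/3}(\log u(\0,L)+\alpha L)$ converges in law to the GOE Tracy--Widom distribution, as first $\e\to0$ and then $\tau\to\infty$.
\end{Cor}

That $\beta\to1$ was shown in \S3. In both halves of the proof of Theorem \ref{gap} we put $L=\tau/\e^2$, choose first $\tau$ large and then $\e$ small, and study $u(\x,KL)$ as the integer $K$ tends to infinity. This suffices because $u(\x,\cdot)$ is decreasing.

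\subsection{An upper bound of $\alpha_+$}

Fix $0<s<1/10$ and put $q=e^{-(1/24+3s)\tau}$. Let $\hat H_k(y,y')$ be the part of $H((kL,y),(k+1)L;y')$ due to the paths that stay in
$$[(k-1)L,(k+1)L]\times[y-\tau/\e,\,y+\tau/\e].$$
Write $L=N\ell+w$ and take $k=y=0$. A path that leaves this rectangle must do one of three things: have a piece that is not good, satisfy $\max_{j\le N}|Y_j|>\tau/\e-2\ell$, or move by more than one unit during $[T_{N\ell},T_L]$. Proposition \ref{bad}, (\ref{tilt}) and Lemma \ref{Q} therefore give
$$\limsup_{\e\to0}\,e^{\beta L}\,\E\|H(\0,L;\cdot)-\hat H_0(0,\cdot)\|_1\le2e^{-\tau/2}.$$

Let $U$ be the length of the set of $y\in[-2s\tau,2s\tau]$ for which $\hat H_0(0,y/\e)<\e qe^{-\beta L}$. On this interval $y^2/2\tau\le s\tau$. By Theorem \ref{kpz} and the last bound,
\begin{equation}\label{U}
\limsup_{\e\to0}\E U\le4s\tau\,\Prob\big[Z(\tau;0,0)\le2qe^{s\tau}\big]+2e^{-\tau/2}/q .
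\end{equation}
By Theorem \ref{known}(a), the right side divided by $\tau$ tends to zero as $\tau\to\infty$.

Put $d=s\tau/\e$ and $J_j=[jd,(j+1)d)$. Call the site $(k,j)$ {\it open} if the set
$$\big\{(y,y')\in J_j\times(J_{j-1}\cup J_{j+1}):\ \hat H_k(y,y')<\e qe^{-\beta L}\big\}$$
has area at most $d^2/10$. By translation invariance and Markov's inequality, a site is closed with probability at most $10\,\E U/(s\tau)$. By (\ref{U}), this is as small as we wish if $\tau$ is large and then $\e$ is small. The states of the sites have a finite range of dependence, bounded in terms of $s$ alone. By comparison with independent oriented percolation \cite{LSS}, there is with positive probability an infinite sequence of open sites $(k,j_k)$, $k\ge0$, with $j_0=0$ and $|j_{k+1}-j_k|=1$. We work on this event, and we assume $s\tau\ge4$.

Suppose that a function $f\ge0$ is at least one on a subset of $J_{j_{k+1}}$ of length $d/2$. The $y\in J_{j_k}$ whose section of the exceptional set above has length at most $d/4$ occupy length at least $3d/5$. For these $y$,
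$$\int\hat H_k(y,y')f(y')\,dy'\ge\tfrac14d\,\e qe^{-\beta L}\ge qe^{-\beta L}.$$
Since $u((0,y),KL)\ge\hat H_0\cdots\hat H_{K-1}\1(y)$, backward induction shows that for every $K$
\begin{equation}\label{many}
u((0,y),KL)\ge(qe^{-\beta L})^K\quad\text{on a subset of $J_0$ of length at least $d/2$}.
\end{equation}

Choose a compact subset of $(\{0\}\times J_0)\setminus A$ that omits length less than $d/4$ of that set. For every $K$ it contains a point satisfying (\ref{many}). It meets only finitely many components of $\R^2\setminus A$, and $u(\cdot,KL)$ vanishes on the bounded ones for large $K$. Harnack's inequality in $\Omega$ then gives $u(\x,KL)\ge c(\omega,\x)(qe^{-\beta L})^K$ for $\x\in\Omega$ and large $K$. Since $\alpha_+$ is constant,
$$\alpha_+\le\beta+\big(\tfrac1{24}+3s\big)\e^2$$
for all small $\e$. As $s$ is arbitrary, the upper bound is proved.

\subsection{A lower bound of $\alpha_-$}

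Fix $0<\theta<1$ and $\tau>2$. Now write $L=N\ell+2w$ and $J_j=[j/\e,(j+1)/\e)$.

\smallskip
{\bf Step 1.} Start the motion at $((k-1)L,y)$. Consider the event that, during $[T_{(k-1)L+w},T_{kL-w}]$, it avoids the discs centred in $\{x_1>(k-1)L+w-\ell^3\}$. Let $\Gamma_k(y,y')$ be the density of $\eta_{T_{kL}}$ on this event. Then $\Gamma_k(y,y')\ge H(((k-1)L,y),kL;y')$.

The kernel $\Gamma_k$ depends only on the points of $\omega$ with $(k-1)L-\ell^3<x_1\le kL+1$. So the kernels with even $k$ are independent, and so are those with odd $k$. Each has the law of
\begin{equation}\label{four}
\psi(G+G')\psi=\varphi G\varphi+(\psi-\varphi)G\psi+\varphi G(\psi-\varphi)+\psi G'\psi .
\end{equation}
Here $G'$ comes from the paths whose pieces are not all good, and it has mean mass $g_N'$. Define
$$X_k(i,j)=e^{\beta L}\|\Gamma_k\|_{L^2(J_i\times J_j)},\qquad \chi(j-i)=\big(\E X_k(i,j)^\theta\big)^{1/2},$$
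and let $\Lambda$ be the supremum of $\sum_{j\in F}\chi(j)$ over the sets $F$ of at most $2\tau/\e$ integers. We claim that, with a universal $C$,
\begin{equation}\label{Lambda}
\limsup_{\e\to0}\Lambda\le C\sqrt{\tau/\theta}\,\big(\E Z(\tau+2;0,0)^\theta\big)^{1/2}.
\end{equation}

Put $\|f\|_*=\sum_{i\in\Z}\|f\|_{L^2[i,i+1]}$. If a random positive kernel $\Gamma$ satisfies $\E\Gamma(y,\R)=g$ for all $y$, then Minkowski's inequality gives
$$\E\|f_1\Gamma f_2\|_{L^2(J_0\times\R)}\le g\|f_2\|_2\int\|f_1(y-\cdot)\|_{L^2(J_0)}\,dy\le\frac{2g}\e\|f_1\|_*\|f_2\|_* .$$
We have $\|\psi\|_*\le Cw^{-1/2}$ and $\|\psi-\varphi\|_*\le Cw$. By Proposition \ref{bad}, the sum of the last three terms of (\ref{four}) therefore has mean norm at most
$$C\e^{-1}(w^{1/2}+e^{-b}/w)\,e^{-\beta L}\le e^{-b/5}e^{-\beta L}.$$
Convolution with $\varphi$ is a contraction of $L^2$ and has range one. So the first term satisfies
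$$e^{\beta L}\|\varphi G\varphi\|_{L^2(J_0\times J_j)}\le2\|Z_\e\|_{L^2([-1,2]\times[j,j+1])}.$$
It follows that
$$\Lambda\le2\sum_{j\in\Z}\Big(\E\|Z_\e\|^\theta_{L^2([-1,2]\times[j,j+1])}\Big)^{1/2}+\frac{2\tau}\e\,e^{-\theta b/10}.$$
Apply Proposition \ref{conv} with $\lambda$ equal to Lebesgue measure on $[-1,2]$. The bound (\ref{tail}) justifies passing to the limit in each expectation and in the sum. Lemma \ref{HS} then gives (\ref{Lambda}).

\smallskip
{\bf Step 2.} The kernels $\Gamma_k$ have heavy tails, so we must restrict the possible crossing points. Divide the plane into half-open squares of side $L$ with corners in $L\Z^2$, and start the motion on $\{0\}\times J_0$. By Lemma \ref{animal} there is a universal $C_1$ with the following property: the paths that visit more than $C_1K$ squares up to time $T_{KL}$ contribute at most $e^{-3KL}$ to $\E u$. By the Borel--Cantelli lemma, their contribution to $\int_{J_0}u((0,y),KL)dy$ is a.s.\ at most $e^{-2KL}$ for large $K$.

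For any other path, the visited squares form a set of at most $C_1K$ squares that is connected through sides or corners and contains the initial square. The $K$ squares containing the points $B_{T_{kL}}$, $1\le k\le K$, form a subset of it, with one square in each column. So there are at most $e^{C_2K}$ possible sequences of such squares, where $C_2$ is universal. Let ${\cal J}$ be the set of sequences $(j_k)$, with $j_0=0$, for which $\eta_{T_{kL}}\in J_{j_k}$ for all $k$ is compatible with one of these sequences of squares. Given the squares, each $j_k$ takes at most $2\tau/\e$ values.

The $L^2$ norm of a kernel bounds its operator norm. By the strong Markov property, therefore, for large $K$
\begin{equation}\label{chain}
\int_{J_0}u((0,y),KL)\,dy\le e^{-2KL}+\e^{-1}e^{-\beta KL}\,\Sigma_K,\qquad
\Sigma_K=\sum_{(j_k)\in{\cal J}}\prod_{k=1}^KX_k(j_{k-1},j_k).
\end{equation}

\smallskip
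{\bf Step 3.} Use the subadditivity of $t\mapsto t^{\theta/2}$, and then the Schwarz inequality to separate even from odd $k$. This gives
$$\E\,\Sigma_K^{\theta/2}\le\sum_{(j_k)\in{\cal J}}\prod_{k=1}^K\chi(j_k-j_{k-1})\le(e^{C_2}\Lambda)^K .$$
Hence a.s.\ $\Sigma_K\le(2e^{C_2}\Lambda)^{2K/\theta}$ for large $K$.

With positive probability $\{0\}\times J_0$ meets $\Omega$. In that case Harnack's inequality bounds the left side of (\ref{chain}) from below by $c(\omega,\x)u(\x,KL)$ for $\x\in\Omega$ and large $K$. Consequently
$$\alpha_-\ge\min\Big\{2,\ \beta-\frac{2\e^2}{\theta\tau}\log(2e^{C_2}\Lambda)\Big\}.$$
Since $\beta\to1$, (\ref{Lambda}) yields
$$\liminf_{\e\to0}\frac{\alpha_--\beta}{\e^2}\ge-\frac{\log(C\tau/\theta)}{\theta\tau}-\frac{\log\E Z(\tau+2;0,0)^\theta}{\theta\tau}.$$
As $\tau\to\infty$ the right side tends to $(1-\theta^2)/24$, by Theorem \ref{known}(b). Letting $\theta\to0$ completes the proof of Theorem \ref{gap}. \qed

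\section{Miscellaneous estimates concerning the sausage}

Recall that the sausage has radius $\rho=e^{-\pi/2\e}$ and that $n=1/4\e$.

\begin{Lem}\label{kac} Let $F$ be a Borel set.

{\rm (a)} For Brownian motion with or without drift, if $n|S[0,t]\cap F|$ has mean at most $m$ from every starting point, then its $k$-th moment is at most $k!\,m^k$. In particular it exceeds $y$ with probability at most $2e^{-y/2m}$.

{\rm (b)} Suppose $|F|\le q$ with $q\ge\e$. Then one may take $m=Cq\log(1/\e)$, both without drift for $t\le1/\e$ and with drift ${\bf e}$ for $t=\infty$.

{\rm (c)} Uniformly in $z_1$, $\int\tilde P_\0[(z_1,z_2)\in S[0,\infty)]\,dz_2\le2\e(1+o(1))$.
\end{Lem}

\pf Part (a) is Kac's moment argument. Write the $k$-th power of the area as an integral over $k$ points of $F$, and order the times at which the sausage covers them. Then integrate the points out one at a time, the last first, by the strong Markov property.

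Let $\sigma$ be the entrance time into the disc of radius $\rho$ about $\z$, and let $K_0$ be the modified Bessel function. We have $E_\0e^{-r^2\sigma/2}\le K_0(r|\z|)/K_0(r\rho)$, with equality if $|\z|\ge\rho$. Take $r=\sqrt{2\e}$, and then take $r=1$ and use the Cameron--Martin formula. We get
$$P_\0[\sigma\le1/\e]\le e\,\frac{K_0(\sqrt{2\e}\,|\z|)}{K_0(\rho)},\qquad
\tilde P_\0[\sigma<\infty]\le e^{z_1+\rho}\frac{K_0(|\z|)}{K_0(\rho)} .$$
Here $K_0(\rho)\sim\log(1/\rho)=\pi/2\e$. The functions $K_0(\sqrt{2\e}\,|\z|)$ and $e^{z_1}K_0(|\z|)$ are at most $C\log(1/\e)$ for $|\z|\ge\e$. Their integrals over $|\z|<\e$ are at most $C\e^2\log(1/\e)$. This proves (b). Part (c) follows from the identity $\int K_0(|\z|)\,dz_2=\pi e^{-|z_1|}$. \qed

\begin{Lem}\label{conc} With $P$-probability at least $1-e^{-\ell^4}$,
$$\big|\,n|S[s,t]|-\tfrac12(t-s)\big|\le\delta\qquad\text{for all }0\le s\le t\le4\ell .$$
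\end{Lem}

\pf Put $h=\sqrt\e$ and $M=\lceil4\ell/h\rceil$, and let $V_i=n|S[(i-1)h,ih]|$ for $1\le i\le M$. By Spitzer \cite{Sp}, the sausage of the unit disc has mean area $2\pi t/\log t+O(t/\log^2t)$ as $t\to\infty$. By scaling,
$$EV_i=\tfrac12h\,\big(1+O(\e\log(1/\e))\big).$$
The $V_i$ are independent, and $EV_i^k\le k!\,h^k$ by Lemma \ref{kac}(a). By Bernstein's inequality, a given sum of consecutive $V_i$ differs from its mean by more than $\delta/4$ with probability at most
$$2\exp\{-c\delta^2/(\ell h)\}\le e^{-\ell^{10}} .$$
If none of these sums does, then $|S[0,Mh]|\le12\ell\e$.

Next let $V_i'=n|S[(i-1)h,ih]\cap S[0,(i-1)h]|$. By the Markov property and Lemma \ref{kac},
$$P\big[V_i'>\e^{3/4},\ |S[0,(i-1)h]|\le12\ell\e\big]\le2\exp\Big\{-\frac{c\,\e^{-1/4}}{\ell\log(1/\e)}\Big\}\le e^{-\ell^{10}}.$$
Outside all these exceptional events, $\sum_iV_i'\le M\e^{3/4}=o(\delta)$. Since
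$$\sum_{i<k\le j}(V_k-V_k')\le n|S[ih,jh]|\le\sum_{i<k\le j}V_k ,$$
the assertion then holds with $\delta/2$ in place of $\delta$ when $s$ and $t$ are multiples of $h$. Monotonicity extends it to all $s$ and $t$. The number of exceptional events is at most $2M^2$. \qed

\begin{Lem}\label{animal} Let $L\ge10$ and $v\ge32$. Let $V$ be the number of squares of a grid of side $L$ visited up to a finite random time $T$. Then, with a universal $c>0$ and for every starting point $\x$,
$$E_\x\big[e^{-n|S[0,T]|};\ V\ge v\big]\le e^{-cLv}.$$
\end{Lem}

\pf Put $t_0=0$, and let $t_{i+1}$ be the first time at which the path is at distance $4$ from the set $\{B_{t_0},\dots,B_{t_i}\}$. Let $M$ be the number of $t_i\le T$. The path up to time $T$ is covered by the $M$ closed discs of radius $4$ about the corresponding points.

Suppose that $V\ge v$. Then at least $v/16\ge2$ of the visited squares are at mutual distances at least $3L$. Within distance $L$ of each of them the path contains an arc of diameter at least $L$. Covering such an arc takes at least $L/8$ of the discs, and no disc meets two of the arcs. Hence $M\ge Lv/128$.

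Consider the segment of the path from time $t_i$ until it leaves the unit disc about $B_{t_i}$. The sausages of these segments are disjoint, and their areas are independent and identically distributed. The first $M-1$ of them lie in $S[0,T]$. A segment lasts at least one unit of time with a fixed positive probability. By Lemma \ref{conc}, the mean of $\exp\{-n\times\text{area}\}$ for one segment is therefore at most $e^{-c}$. So the expectation in the lemma is at most $\exp\{-c(Lv/128-1)\}$. Since $Lv\ge320$, the lemma follows. \qed

\end{document}
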